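\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Bulk universality for sparse non-Hermitian random matrices\\ with fixed mean degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the local eigenvalue statistics of $n\times n$ non-Hermitian random matrices with iid entries and on average $p$ non-zero entries in a row, where $p$ does not grow with $n$. The non-zero entries are complex and have a density, for example a Gaussian one. We prove that for every sufficiently large fixed $p$ and every $z_0$ with $p^{-1/10}<|z_0|<1$, the eigenvalues near $z_0$, rescaled by the limiting density, converge to the Ginibre point process. Earlier results on bulk universality required $p$ to grow like a power of $n$. The proof exchanges part of the smallest non-zero entries for a dense Gaussian matrix.
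\end{abstract}

\section{Introduction}
We consider the $n\times n$ random matrices
\begin{equation}\label{sparse}
X=X_n=(x_{jk})_{j,k=1}^n,\qquad x_{jk}=d_{jk}w_{jk},
\end{equation}
where all $d_{jk}$ and $w_{jk}$ are independent, and $d_{jk}$ equals $p^{-1/2}$ with probability $p/n$ and $0$ otherwise. The $w_{jk}$ are copies of a complex random variable $w$ such that
\begin{equation}\label{w}
\begin{gathered}
\E w=0,\qquad \E|w|^2=1,\qquad \E|w|^q<\infty\ \text{ for all } q,\\
w \text{ has a bounded density on } \C, \text{ which is bounded away from zero near the origin.}
\end{gathered}
\end{equation}
The basic example is the standard complex Gaussian. Thus $X$ is the weighted adjacency matrix of a directed Erd\H{o}s--R\'enyi graph of mean degree $p$. In our results $p$ is fixed.

On the global scale, sparse matrices obey the circular law whenever $p\to\infty$ \cite{RT,SSS2}. For bounded degree the limit is different. Its existence was proved by Sah, Sahasrabudhe and Sawhney \cite{SSS} for directed Erd\H{o}s--R\'enyi graphs, and it was identified by He and Huang \cite{HH} for random regular digraphs.

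On the local scale $n^{-1/2}$ one expects, in the bulk, the \emph{Ginibre point process}. This is the determinantal process on $\C$ with kernel
\begin{equation}\label{kernel}
\mathcal K(\zeta_1,\zeta_2)=\pi^{-1}\exp\{\zeta_1\bar\zeta_2-|\zeta_1|^2/2-|\zeta_2|^2/2\}.
\end{equation}
For dense complex matrices this was proved by Tao and Vu \cite{TV} under four matching moments, and by Maltsev and Osman \cite{MO} without moment matching. For $p\ge n^\alpha$, $\alpha>0$, edge universality is due to He \cite{He} and bulk universality to Osman \cite{Os}. Alt and Timhadjelt \cite{AT} proved delocalization of bulk eigenvectors away from the origin for $p\ge C(\log n)^{12/13}$. In the Hermitian setting, universality at bounded degree was predicted by Mirlin and Fyodorov \cite{MF} and was recently proved for random regular graphs \cite{HHW,OAI}.

For fixed $p$ and Gaussian $w$, Afanasiev and Shcherbina \cite{AS} computed the local limit of the second correlation function of the characteristic polynomials of \eqref{sparse}. They found three regimes. Even in the regime closest to the Ginibre ensemble, the limit contains an additional factor that depends on $p$. They also pointed out that bulk universality of the eigenvalues of sparse matrices was open.

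The goal of this paper is to prove bulk universality at fixed $p$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $X$, and put
\[
\A_p=\{z\in\C:\ p^{-1/10}<|z|<1\}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
Let $w$ satisfy \eqref{w}. There is $p_0$, depending only on the law of $w$, such that for every fixed $p\ge p_0$ and every $z_0\in\A_p$ the point process
\[
\sum_{j=1}^n\delta_{\sqrt{n\sigma_p(z_0)}\,(\lambda_j-z_0)}
\]
converges in distribution, in the vague topology, to the Ginibre point process as $n\to\infty$. Here $\sigma_p$ is the function described in Theorem \ref{thm:dens}.
\end{thm}

The scale is given by the limiting density of eigenvalues, which we construct along the way.

\begin{thm}\label{thm:dens}
Under the same assumptions there is a continuous function $U$ on $\A_p$ such that $n^{-1}\log|\det(X-z)|^2\to U(z)$ in probability for every $z\in\A_p$. The distribution $\sigma_p=\partial_z\partial_{\bar z}U$ is a continuous, strictly positive function. On $\A_p$ the empirical eigenvalue distribution converges vaguely in probability to the measure with density $\sigma_p/\pi$.
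\end{thm}

In particular, for large $p$ the non-universal factor found in \cite{AS} leaves no trace in the local eigenvalue statistics. The theorems do not cover small $p$, the disk $|z|\le p^{-1/10}$, or weights without a density. The convergence is that of point processes, and we make no claim about the correlation functions of $X$. The size of $p$ is used only in Proposition \ref{p:reg}.

The idea of the proof is as follows. About $n\theta^2$ non-zero entries of $X$ have modulus at most $\theta$, and they contribute a variance of order $\theta^4$ to each row. We change the law of these entries by a signed measure which lowers the variance by $t\asymp\theta^4$ and preserves all other moments up to a high order. We then add a dense Gaussian matrix with entries of variance $t/n$. The new ensemble has the same local statistics as $X$, provided that the relevant resolvent entries are much smaller than $\theta^{-1}$. Since the order of matching is arbitrary, we can take $t$ as large as $n^{-\varepsilon}$ with a very small $\varepsilon$. The sparse matrix then has to be understood only on the scale $n^{-\varepsilon}$.

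This construction combines two ideas from the Hermitian theory. One is the reverse heat flow of Erd\H{o}s, P\'ech\'e, Ram\'irez, Schlein and Yau \cite{EPRSY}. The other is the use of the small entries as a Gaussian component, by Aggarwal, Lopatto and Yau \cite{ALY} for L\'evy matrices. Our analysis of the Gaussian perturbation follows \cite{MO}. The two-resolvent hypotheses of that paper are not available to us, so we redo the computation allowing losses of powers of $t$.

The paper is organized as follows. Section \ref{s:gauss} treats Gaussian perturbations of a deterministic matrix by an integral representation and a saddle-point analysis. Section \ref{s:res} contains the resolvent estimates, and Section \ref{s:comp} the comparison of the two ensembles. Theorems \ref{thm:main} and \ref{thm:dens} are proved in Section \ref{s:proof}.

\section{Gaussian perturbations}\label{s:gauss}
We first fix the notation. Let $\varepsilon>0$ be a sufficiently small absolute constant, and let
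\[
\delta=\varepsilon/100,\qquad t\in I_n=[n^{-\varepsilon}/2,\,2n^{-\varepsilon}],\qquad \tau=t/n .
\]
By $\Xi$ we denote an $n\times n$ matrix of independent circular complex Gaussians of variance $\tau$, independent of everything else. We write $O_*(x)$ for a quantity bounded by $Cn^{C_0\varepsilon}x$, where $C$ does not depend on $n$ and $C_0$ is an \emph{absolute} constant. Finitely many $C_0$ occur, and we take $\varepsilon$ so small that $C_0\varepsilon\le10^{-3}$ for all of them. We fix a compact set $K\subset\A_p$. All estimates hold for large $n$, uniformly in $z_0\in K$ and $t\in I_n$. \emph{Overwhelming probability} means probability at least $1-n^{-D}$ for every fixed $D$.

For an $n\times n$ matrix $A$, $z\in\C$ and $\eta>0$ put $B=A-z$ and
\begin{gather*}
H=(\eta^2+B^*B)^{-1},\qquad \tilde H=(\eta^2+BB^*)^{-1},\\
G=G_A(z,\eta)=\begin{pmatrix}-i\eta&B\\B^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}i\eta\tilde H&BH\\B^*\tilde H&i\eta H\end{pmatrix},\\
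m_A(z,\eta)=\frac\eta n\tr H,\qquad \Phi_A(z,\eta)=\frac1n\log\det(\eta^2+B^*B).
\end{gather*}
We use the following standard facts: $\|G\|\le\eta^{-1}$, $\partial_\eta\Phi=2m$, $|G_{xy}|=|G_{yx}|$ for coordinate indices, and the Ward identity $GG^*=G^*G=\eta^{-1}\Im G$. For unit vectors $x,y$ write $G_{xy}=x^*Gy$. Then $\eta\Im G_{xx}$ increases in $\eta$, $\eta^{-1}\Im G_{xx}$ decreases in $\eta$, and
\begin{equation}\label{ward}
|\partial_\eta G_{xy}|=|(G^2)_{xy}|\le\eta^{-1}(\Im G_{xx}\Im G_{yy})^{1/2}.
\end{equation}

Let $c_1=c_1(p,K)>0$ be the constant provided by Proposition \ref{p:reg} below. We call $A$ \emph{regular at $z_0$} if for all $|z-z_0|\le n^{-1/20}$ and $t^2\le\eta\le1$
\begin{equation}\label{reg}
\|A\|\le n^\delta,\qquad c_1\le\eta+m_A(z,\eta)\le5,\qquad \max_{x,y\le 2n}|G_A(z,\eta)_{xy}|\le n^\delta .
\end{equation}
For such $A$ and $z$ the equation $t\,m_A(z,\eta)=\eta$ has a unique solution $\eta_*>0$, and $c_1t/2\le\eta_*\le5t$. Define
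\begin{equation}\label{UA}
U_A(z)=\max_{\eta>0}\big(\Phi_A(z,\eta)-\eta^2/t\big).
\end{equation}
The function under the maximum is concave in $\eta^2$, and the maximum is attained at $\eta_*$. There its second derivative in $\eta^2$ equals $-n^{-1}\tr H^2\le-t^{-2}$. By implicit differentiation, the derivatives of $U_A$ of order one to three are $O_*(1)$, and
\begin{equation}\label{sigma}
\sigma_A(z):=\partial_z\partial_{\bar z}U_A(z)=\frac1n\Big(\eta^2\tr H\tilde H+\frac{|\tr BH^2|^2}{\tr H^2}\Big)\Big|_{\eta=\eta_*}
\ge\frac{\eta_*^2}{(\eta_*^2+\|B\|^2)^2}\ge t^3 .
\end{equation}

\begin{prop}\label{p:gauss}
Let $A$ be regular at $z_0$, let $\sigma=\sigma_A(z_0)$, and let $R_k$ be the $k$-point correlation function of the eigenvalues of $A+\Xi$. For fixed $k$, uniformly in $A$ and in bounded $\zeta_1,\dots,\zeta_k$,
\[
(n\sigma)^{-k}R_k\Big(z_0+\frac{\zeta_1}{\sqrt{n\sigma}},\dots,z_0+\frac{\zeta_k}{\sqrt{n\sigma}}\Big)=\det\big(\mathcal K(\zeta_i,\zeta_j)\big)_{i,j=1}^k+o(1).
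\]
\end{prop}

In the proof we replace $A$ by $A-z_0$ and put $z_j=\zeta_j/\sqrt{n\sigma}=O_*(n^{-1/2})$ and $\eta=\eta_*$.

\subsection{Integral representation}
The partial Schur decomposition \cite[Corollary 4.2]{MO}, after integration over the Gaussian entries above the diagonal, gives
\begin{equation}\label{schur}
R_k(z_1,\dots,z_k)=|\triangle(z)|^2\int F(A_k)\prod_{j=1}^k\frac{e^{-\|(A_{j-1}-z_j)v_j\|^2/\tau}}{(\pi\tau)^{n-j+1}}\,dv_j .
\end{equation}
Here $\triangle$ is the Vandermonde determinant and $A_0=A$. The vector $v_j$ runs over the unit sphere of the space on which $A_{j-1}$ acts, $dv_j$ is the surface measure divided by $2\pi$, and $A_j$ is the compression of $A_{j-1}$ to $v_j^\perp$. Finally,
\[
F(A_k)=\E\prod_{j=1}^k|\det(A_k+\Xi'-z_j)|^2,
\]
where $\Xi'$ is the $(n-k)\times(n-k)$ corner of $\Xi$.

Write the determinants as Grassmann integrals, as in \cite{AS,MO}, with vectors $\phi_j$ for the determinants and $\vartheta_j$ for their conjugates. The average over $\Xi'$ produces $\exp\{-\tau\sum_{i,j}(\phi_j^+\vartheta_i)(\vartheta_i^+\phi_j)\}$. The Hubbard--Stratonovich transformation then yields the duality formula
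\begin{equation}\label{dual}
F(A_k)=\int_{\C^{k\times k}}\frac{e^{-\tr QQ^*/\tau}}{(\pi\tau)^{k^2}}\,\mathcal D(Q)\,dQ,\qquad
\mathcal D(Q)=\det\begin{pmatrix}A_k-Z&Q\\-Q^*&A_k^*-Z^*\end{pmatrix}.
\end{equation}
Here $Z=\diag(z_1,\dots,z_k)$, and each matrix is tensored with the identity of the other factor of $\C^k\otimes\C^{n-k}$.

From now on $H$ and $\tilde H$ refer to $A$ and $z=0$. Put
\begin{gather*}
h=\tr H^2,\qquad \beta=\tr AH^2,\qquad L_j=\log\det(\eta^2+A_j^*A_j),\\
\ell(z)=-2\Re(z\tr HA^*)-\Re\big(z^2\tr(HA^*)^2\big),
\end{gather*}
so that $\tr H=1/\tau$ and $n\sigma=\eta^2\tr H\tilde H+|\beta|^2/h$. Let
\[
\Gamma(A)=\begin{pmatrix}A&\eta\\-\eta&A^*\end{pmatrix}^{-1}=\begin{pmatrix}HA^*&-\eta H\\\eta\tilde H&AH\end{pmatrix}.
\]
The matrix $\Gamma(A_j)$ has norm at most $1/\eta$. Extended by zero, it differs from $\Gamma(A)$ by a matrix of rank at most $2j$. Hence all the traces above change by $O_*(1)$ when $A$ is replaced by $A_j$.

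Let $P$ be a Hermitian $k\times k$ matrix with $\|P\|\le n^{-1/5}$, let $W$ be unitary, and let $Z'=WZ^*W^*$. We expand $\tr\log$ to second order around $\Gamma(A_k)^{-1}$, using $\tr HA^*AH=\tr H-\eta^2h$ and $\tilde HA=AH$. The terms containing $\tr H$ cancel against those containing $1/\tau$, and we get
\begin{multline}\label{expan}
\log\det\begin{pmatrix}A_k-Z&\eta+P\\-\eta-P&A_k^*-Z'\end{pmatrix}-\frac{\tr(\eta+P)^2}{\tau}
=k\Big(L_k-\frac{\eta^2}\tau\Big)+\sum_{j}\ell(z_j)+\eta^2\tr H\tilde H\,\tr ZZ'\\
-2\eta^2h\tr P^2+2\eta\tr P(\bar\beta Z+\beta Z')+O_*(n^{-1/2}+n\|P\|^3).
\end{multline}
The same expansion with a scalar $Z$ and $P=0$ gives
\begin{equation}\label{expan1}
\log\det\big(\eta^2+(A_{j-1}-z_j)^*(A_{j-1}-z_j)\big)=L_{j-1}+\ell(z_j)+\eta^2|z_j|^2\tr H\tilde H+O_*(n^{-1/2}).
\end{equation}

\subsection{Integrals over the spheres}
Let $J_j$ be the integral over $v_j$ of the $j$-th factor of the product in \eqref{schur}. Dividing this factor by $J_j$, we regard $v_j$ as a random vector, given $v_1,\dots,v_{j-1}$.

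\begin{lem}\label{l:sphere}
Uniformly in $v_1,\dots,v_{j-1}$,
\[
J_j=\frac{1+o(1)}{\pi\sqrt{2\pi\tau^2h}}\exp\Big\{\frac{\eta^2}\tau-L_{j-1}-\ell(z_j)-\frac{\Re(\bar\beta^2z_j^2)}h-|\zeta_j|^2\Big\}.
\]
Moreover, $e^{L_j-L_{j-1}}=O_*(1)$ always, and $e^{L_j-L_{j-1}}=(1+o(1))\,\tau^2h\,n\sigma$ with overwhelming probability.
\end{lem}
\begin{proof}
Let $H_j=(\eta^2+(A_{j-1}-z_j)^*(A_{j-1}-z_j))^{-1}$. Let $\xi$ be a circular Gaussian vector with covariance $\tau H_j$, and let $f$ be the density of $\|\xi\|^2$. In polar coordinates one finds
\[
J_j=\pi^{-1}f(1)\,e^{\eta^2/\tau}\det H_j ,
\]
and $v_j$ has the law of $\xi$ conditioned on $\|\xi\|=1$.

The variable $\|\xi\|^2$ is a sum of $n-j+1$ independent exponential variables whose means have ratios $O_*(1)$. By Fourier inversion, the density of the standardized sum differs from the standard normal density by $O_*(n^{-1/2})$, uniformly on the line. The mean of $\|\xi\|^2$ is $1+2\tau\Re(\bar\beta z_j)+O_*(n^{-1})$, and its variance is $\tau^2h\,(1+O_*(n^{-1/2}))$. Since $|\beta z_j|^2/h\le|\zeta_j|^2$, we obtain
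\[
f(1)=(1+o(1))(2\pi\tau^2h)^{-1/2}\exp\big\{-\big(\Re(\bar\beta^2z_j^2)+|\beta z_j|^2\big)/h\big\}.
\]
Together with \eqref{expan1} this gives the formula for $J_j$.

Let $T$ be Hermitian with $\|T\|=O_*(1)$, and let $\lambda=\pm\sqrt n$. Then
\[
\E e^{\lambda v_j^*Tv_j}=\frac{f_\lambda(1)}{f(1)\det(1-\lambda\tau H_jT)}\le\exp\{\lambda\tau\tr H_jT+O_*(1)\},
\]
where $f_\lambda$ is the density of $\|\xi\|^2$ under the Gaussian law tilted by $e^{\lambda\xi^*T\xi}$, and $f_\lambda=O_*(\sqrt n)$ by the same local limit theorem. Hence $|v_j^*Tv_j-\tau\tr H_jT|\le n^{-1/4}$ with overwhelming probability.

By Jacobi's identity for complementary minors, $e^{L_j-L_{j-1}}$ is the determinant of the $2\times2$ matrix $(v_j^*\Gamma_{ab}v_j)_{a,b=1}^2$, where $\Gamma_{ab}$ are the blocks of $\Gamma(A_{j-1})$. So it is $O_*(1)$. Applying the last estimate to the real and imaginary parts of the blocks, we find that with overwhelming probability it equals
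\[
\tau^2\big(|\beta|^2+\eta^2h\tr H\tilde H\big)+O_*(n^{-1/4})=\tau^2h\,n\sigma+O_*(n^{-1/4}).
\]
It remains to note that $\tau^2h\,n\sigma\ge\sigma\ge t^3$.
\end{proof}

\subsection{Saddle-point analysis}
\begin{lem}\label{l:char}
Uniformly in $v_1,\dots,v_k$,
\[
|\triangle(z)|^2F(A_k)=\frac{(2\pi)^{k/2}\big(\det(e^{\zeta_i\bar\zeta_j})+o(1)\big)}{(\tau^2h)^{k^2/2}(n\sigma)^{k(k-1)/2}}
\prod_{j=1}^k\exp\Big\{L_k-\frac{\eta^2}\tau+\ell(z_j)+\frac{\Re(\bar\beta^2z_j^2)}h\Big\}.
\]
\end{lem}
\begin{proof}
Write $Q=(\eta+P)W$ with $\eta+P\ge0$ and $W$ unitary. We first discard the region $\|P\|>n^{-1/5}$. Let $q_i$ and $\alpha_a$ be the singular values of $Q$ and $A_k$. For $Z=0$ the matrix in \eqref{dual} has singular values $(q_i^2+\alpha_a^2)^{1/2}$, each counted twice. Put $\varrho=\|Z\|$. Weyl's inequality and $(x+\varrho)^2\le(1+\varrho)(x^2+\varrho)$ give
\[
e^{-\tr QQ^*/\tau}|\mathcal D(Q)|\le\exp\Big\{\sum_iS(q_i^2+\varrho)+O_*(\sqrt n)\Big\},\qquad S(y)=\log\det(y+A_k^*A_k)-y/\tau .
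\]
The function $S$ is concave, $S'(\eta^2)=O_*(1)$, and $-S''\ge n^{1-5\delta}$ on $(0,2]$. So the region contributes at most $\exp\{kS(\eta^2)-n^{0.55}\}$ to \eqref{dual}. This is negligible, because the factor multiplying $\det(e^{\zeta_i\bar\zeta_j})$ in the lemma is $\exp\{kS(\eta^2)+O_*(\sqrt n)\}$.

In the remaining region, conjugation by $\diag(1,W)$ turns $\mathcal D(Q)$ into the determinant in \eqref{expan}. The Jacobian is
\[
dQ=\frac{\pi^{k(k+1)/2}}{\prod_{j<k}j!}\prod_{i,j=1}^k(q_i+q_j)\,dP\,dW,
\]
where $dW$ is the Haar probability measure and $dP=\prod_idP_{ii}\prod_{i<j}d^2P_{ij}$. The product equals $(2\eta)^{k^2}(1+o(1))$.

Put $a=2\eta^2h$ and $\hat P=\sqrt a\,P$. The coefficient of $\hat P$ in the linear term of \eqref{expan} is bounded, and so is the term with $\tr ZZ'$. The error in \eqref{expan} is both $O_*(n^{-1/2})(1+\|\hat P\|^3)$ and $o(1)(1+\|\hat P\|^2)$. Thus we may drop it and extend the integral to all Hermitian $P$, at the cost of an additive $o(1)$ in the integral over $(\hat P,W)$. The Gaussian integral over $P$ equals
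\[
(\pi/a)^{k^2/2}\,2^{-k(k-1)/2}\exp\Big\{\frac1h\sum_j\Re(\bar\beta^2z_j^2)+\frac{|\beta|^2}h\tr ZZ'\Big\}.
\]
The total coefficient of $\tr ZZ'$ is therefore $n\sigma$. The Harish-Chandra--Itzykson--Zuber formula gives
\[
\int e^{n\sigma\tr ZWZ^*W^*}dW=\Big(\prod_{j<k}j!\Big)\frac{\det(e^{\zeta_i\bar\zeta_j})}{|\triangle(\zeta)|^2}.
\]
Collecting the constants proves the lemma.
\end{proof}

Now substitute Lemmas \ref{l:sphere} and \ref{l:char} into \eqref{schur}. The terms $\eta^2/\tau$, $\ell(z_j)$ and $\Re(\bar\beta^2z_j^2)/h$ cancel, and
\[
R_k=\frac{\det(\mathcal K(\zeta_i,\zeta_j))+o(1)}{(\tau^2h)^{k(k+1)/2}(n\sigma)^{k(k-1)/2}}\ \E\prod_{j=1}^ke^{j(L_j-L_{j-1})}.
\]
By Lemma \ref{l:sphere} the expectation is $(1+o(1))(\tau^2h\,n\sigma)^{k(k+1)/2}$. This proves Proposition \ref{p:gauss}.

\section{Resolvent estimates}\label{s:res}
Let $\nu$ be $p$ times the law of $w/\sqrt p$, so that the entries of $X$ have law $(1-p/n)\delta_0+\nu/n$. Let $\nu_t$ be a positive measure with
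\begin{equation}\label{nut}
\nu_t\le2\nu,\qquad \nu_t(\C)=p,\qquad \int x\,d\nu_t=0,\qquad \int|x|^2d\nu_t=1-t .
\end{equation}
Let $Y=(y_{jk})$ be the $n\times n$ matrix with iid entries of law $(1-p/n)\delta_0+\nu_t/n$. We choose $\nu_t$ in Section \ref{s:comp}. Here we prove two statements.

\begin{prop}\label{p:reg}
There is $p_0$, depending only on the law of $w$, such that for $p\ge p_0$ and a suitable $c_1=c_1(p,K)>0$ the matrix $Y$ is regular at $z_0$ with probability $1-o(1)$.
\end{prop}

\begin{prop}\label{p:flow}
Let $A$ be regular at $z_0$, let $|z-z_0|\le n^{-1/20}$, and put $M=A+\Xi$ and $\eta_-=n^{-1-\delta}$. With overwhelming probability,
\begin{equation}\label{flow1}
\max_{x,y\le2n}|G_M(z,\eta_-)_{xy}|\le n^{3\delta},\qquad |\Phi_M(z,\eta_-)-U_A(z)|\le n^{-1/2}.
\end{equation}
Moreover,
\begin{equation}\label{flow2}
\E\,n\big(\Phi_M(z,\eta_-)-\Phi_M(z,0)\big)\le n^{-\delta}.
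\end{equation}
\end{prop}

\subsection{Proof of Proposition \ref{p:reg}}
Fix $z=z_0$ and $\eta\in[t^2,1]$, and put $r=p^{-1/10}$. In this subsection $C$ and $c$ depend only on the law of $w$, while $C_p$ and $c_p$ may also depend on $p$ and $K$.

We work with the $N\times N$ corners of $Y$, where $n-2\sqrt n\le N\le n$. For such a corner write
\[
G=\begin{pmatrix}i\tilde g&W^*\\W&ig\end{pmatrix},
\]
and let $G_{[jl]}$ be the $2\times2$ submatrix with rows $j,N+j$ and columns $l,N+l$. By transposition, the diagonals of $g$ and $\tilde g$ have the same law. A prime marks the quantities of the minor without the first row and column, and $\Pb'$, $\E'$ are conditional on this minor.

Let $\mathbf u=(y_{1j})_{j\ge2}$ be the first row and $\mathbf v=(y_{j1})_{j\ge2}$ the first column, and put
\[
a=\eta+\mathbf ug'\mathbf u^*,\qquad b=\eta+\mathbf v^*\tilde g'\mathbf v,\qquad s=y_{11}-\mathbf uW'\mathbf v .
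\]
The Schur complement formula gives an exact form of the cavity equations of \cite{RP}: for $l\ge2$,
\begin{equation}\label{cav}
G_{[11]}=\frac1{ab+|z-s|^2}\begin{pmatrix}ib&s-z\\\bar s-\bar z&ia\end{pmatrix},\qquad
G_{[1l]}=-G_{[11]}\sum_{j\ge2}\begin{pmatrix}0&y_{1j}\\\bar y_{j1}&0\end{pmatrix}G'_{[jl]} .
\end{equation}
Under $\Pb'$ the variables $a$ and $b$ are independent. We have
\begin{equation}\label{basic}
g_{11}\le\min\Big(\frac1b,\frac a{|z-s|^2}\Big),\qquad
\E'\{|s|^2\mid\mathbf u\}\le\frac{1+\|\mathbf u\|^2}{n\eta^2},\qquad \E'|s|^2\le\frac2{n\eta^2}.
\end{equation}
Rosenthal's inequality in a Hilbert space \cite{Pi} gives, for deterministic vectors $h_j$ and $q\ge1$,
\begin{equation}\label{ros}
\E\Big\|\sum_jy_{1j}h_j\Big\|^{2q}\le C(q)\Big[\Big(\frac1n\sum_j\|h_j\|^2\Big)^q+\frac{p^{1-q}}n\sum_j\|h_j\|^{2q}\Big].
\end{equation}
We use it only for $q$ bounded by an absolute constant.

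Let $q_1=6000$. Since $\varepsilon$ is small, $\eta^{-q_1}\le n^{1/20}$. Put $\gamma_q=\E g_{11}^q$, computed for $N=n$, and $\mu=\eta+\gamma_1$. Let $\mathcal G$ be the event that
\[
\Big|\frac1n\sum_j(g'_{jj})^q-\gamma_q\Big|\le n^{-1/4},\qquad\Big|\frac1n\sum_j(\tilde g'_{jj})^q-\gamma_q\Big|\le n^{-1/4},\qquad q=1,\dots,q_1 .
\]
Replacing a row, or deleting a row and the corresponding column, changes $G$ by a matrix of rank at most $2$ and norm at most $2/\eta$. It therefore changes these averages by at most $4q\eta^{-q}/n$. By McDiarmid's inequality, $\Pb(\mathcal G^c)\le e^{-n^{1/3}}$ for every $N$ in our range. Thus $\mathcal G^c$ is negligible in all estimates below. Note also that $n^{-1/4}=o(\mu^{q})$ for $q\le q_1$.

\begin{lem}\label{l:mom}
For large $p$ we have $c_p\le\mu\le4$. On $\mathcal G$,
\[
\E'a^q+\E'b^q\le C\mu^q\quad(q\le q_1),\qquad \Pb'(b<\mu/2)\le\omega:=2\exp\{-cp^{3/5}\}.
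\]
\end{lem}
\begin{proof}
Let $2\le q\le q_1$. Applying \eqref{ros} to the rows of $(g')^{1/2}$, we get $\E'a^q\le C(\mu^q+p^{1-q}\gamma_q)$ on $\mathcal G$, and the same bound holds for $b$. If $|s|\le r/2$, then $g_{11}\le4a/r^2$. By \eqref{basic}, the event $|s|>r/2$ contributes at most $C_p\eta^{-q-2}/n=o(\mu^q)$ to $\gamma_q$. Hence
\[
\gamma_q\le Cr^{-2q}(\mu^q+p^{1-q}\gamma_q).
\]
Since $r^{-2q}p^{1-q}\le p^{-3/5}$, for large $p$ we obtain $\gamma_q\le Cr^{-2q}\mu^q$. This gives the moment bounds for $a$ and $b$. Also $\E'a=(1+o(1))\mu$.

The off-diagonal part of $\mathbf v^*\tilde g'\mathbf v$ has second moment at most $2/(n\eta^2)=o(\mu^2)$. The rest of $b$ is $\eta+\sum_j\chi_j$, where $\chi_j=|y_{j1}|^2\tilde g'_{jj}\ge0$ are independent. It has mean $(1+o(1))\mu$, and $\sum_j\E'\chi_j^2\le C\mu^2/(pr^4)=C\mu^2p^{-3/5}$. The bound on $\Pb'(b<\mu/2)$ follows from the inequality
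\[
\Pb\Big(\sum_j(\chi_j-\E\chi_j)\le-x\Big)\le\exp\Big\{-x^2\Big/2\sum_j\E\chi_j^2\Big\},
\]
valid for independent non-negative variables.

Use $g_{11}\le1/b$ when $b\ge\mu/2$, and the second bound on $g_{11}$ in \eqref{basic} otherwise. By the independence of $a$ and $b$,
\[
\gamma_1\le2/\mu+5r^{-2}\omega\mu+o(\mu)\le2/\mu+\mu/2 .
\]
So $\mu\le1+2/\mu+\mu/2$, which implies $\mu\le4$.

Finally, let $R=(1+\max_K|z|)/2<1$. When $|z-s|\le R$ we have $g_{11}\ge a/R^2-a^2b/R^4$. The opposite event has probability at most $C_p/(n\eta^2)$. Therefore
\[
\mu\ge\gamma_1\ge(R^{-2}-o(1))\mu-C\mu^3,
\]
and $\mu\ge c_p$ follows.
\end{proof}

To bound all the $g_{jj}$ simultaneously we need probabilities smaller than $1/n$. At this precision the short cycles of the graph matter. They are controlled by the next lemma.

\begin{lem}\label{l:ball}
For large $p$, $N\ge n-\sqrt n$ and $n^{-\delta}\le x\le r/2$, we have $\Pb(|z-s|\le x)\le C_p\,x^{1/2}/n$.
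\end{lem}
\begin{proof}
We first bound $\mathcal I_N=\E\sum_l\|G_{[1l]}\|^4$. Let $\xi_l$ and $\tilde\xi_l$ be the first and second rows of the sum in \eqref{cav}. Given the minor, $\xi_l$ is linear in $\mathbf u$ and $\tilde\xi_l$ is linear in $\bar{\mathbf v}$. When $|s|\le r/2$,
\[
\|G_{[11]}\|\le Cr^{-2}(1+a+b),\qquad \|G_{[1l]}\|\le Cr^{-2}\big((1+b)\|\xi_l\|+(1+a)\|\tilde\xi_l\|\big).
\]
Under $\Pb'$ the two factors in each product are independent. By \eqref{ros},
\[
\E'\|\xi_l\|^4+\E'\|\tilde\xi_l\|^4\le\frac C{n^2\eta^4}+\frac C{pn}\sum_j\|G'_{[jl]}\|^4 .
\]
The event $|s|>r/2$ contributes at most $C_p\eta^{-6}/n$ to $\mathcal I_N$, since $\sum_l\|G_{[1l]}\|^4\le C\eta^{-4}$ always. Lemma \ref{l:mom} and exchangeability now give
\[
\mathcal I_N\le C_p+Cr^{-8}p^{-1}\mathcal I_{N-1}\le C_p+\tfrac12\mathcal I_{N-1}.
\]
Iterating from the bound $\mathcal I_N\le C\eta^{-4}$, we get $\mathcal I_N\le C_p$ for $N\ge n-\sqrt n-1$.

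Write $s=\sum_{l\ge1}\beta_ly_{l1}$, where $\beta_1=1$ and $\beta_l=-(\mathbf uW')_l$ for $l\ge2$. These coefficients are independent of the first column. Put $B_q=\sum_l|\beta_l|^q$. Then $\E B_2^3\le C_p\eta^{-6}$, and \eqref{ros} gives $\E B_4\le C_p(1+\mathcal I_{N-1})\le C_p$.

Condition on the coefficients, and call $l$ large if $|\beta_l|\ge x^{1/4}$. There are at most $B_4/x$ large indices. Since $\nu_t$ has a bounded density, for each large $l$ the event $\{y_{l1}\ne0,\ |z-s|\le x\}$ has probability at most $C_px^{3/2}/n$.

If $y_{l1}=0$ for all large $l$ and $|z-s|\le x$, then the sum over the other indices has modulus at least $r/2$. By \eqref{ros} with $q=3$, this has probability at most $C_p(B_2^3/n^3+x^{1/2}B_4/n)$. Adding the two bounds and taking the expectation proves the lemma.
\end{proof}

\begin{lem}\label{l:tail}
Let $\Lambda=n^{\delta/2}$. For large $p$ and $N=n$, we have $\Pb(g_{11}>\Lambda)\le C_p\Lambda^{-1/16}/n$.
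\end{lem}
\begin{proof}
Put $q_2=\lceil16/\delta\rceil$, $\varphi(x)=\min(x/\Lambda,1)^{q_2}$ and $T_N=\E\varphi(g_{11})$, where $N\ge n-\sqrt n$. If $g_{11}\le\Lambda^{3/4}$, then $\varphi(g_{11})\le n^{-2}$. Otherwise \eqref{basic} shows that $b<\mu/2$ and that one of the following holds:
\[
\text{(i) }|z-s|\le\Lambda^{-1/8};\qquad\text{(ii) }|s|>r/2\text{ and }a>\Lambda^{1/2};\qquad\text{(iii) }|s|\le r/2 .
\]
By Lemma \ref{l:ball}, case (i) has probability at most $C_p\Lambda^{-1/16}/n$. By \eqref{basic}, the Cauchy--Schwarz inequality and Lemma \ref{l:mom}, case (ii) has probability at most
\[
\frac{C_p}{n\eta^2}\,\Pb(a>\Lambda^{1/2})^{1/2}\le\frac{C_p}{n\eta^2}\,\Lambda^{-q_1/4}\le C_p\,n^{-1-\varepsilon}.
\]

In case (iii) we have $\varphi(g_{11})\le\mathbf 1_{b<\mu/2}\,\varphi(4a/r^2)$. Let $\bar\varphi=n^{-1}\sum_j\varphi(g'_{jj})$, so that $\E\bar\varphi\le T_{N-1}$. The $\Pb'$-probability that $y_{1j}\ne0$ for some $j$ with $g'_{jj}>\Lambda$ is at most $p\bar\varphi$. Applying \eqref{ros} with $q=q_2$ to the other indices, we obtain on $\mathcal G$
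\[
\E'\varphi(4a/r^2)\le p\bar\varphi+C_p\Lambda^{-q_2}+Cr^{-2q_2}p^{1-q_2}\bar\varphi\le(p+1)\bar\varphi+C_pn^{-2}.
\]
By the independence of $a$ and $b$, case (iii) contributes at most $\omega(p+1)T_{N-1}+C_pn^{-2}$. For large $p$ we have $\omega(p+1)\le1/2$. Thus $T_N\le\frac12T_{N-1}+C_p\Lambda^{-1/16}/n$. Iterating from $T_N\le1$ proves the lemma.
\end{proof}

We can now check \eqref{reg}. The $\ell^1$ norms of the rows and columns of $Y$ have bounded moments of all orders. So $\|Y\|\le n^\delta$ with probability $1-o(1)$, by the Schur test. The bounds on $\eta+m_Y(z_0,\eta)$ follow from Lemma \ref{l:mom} and McDiarmid's inequality on a grid of $\eta$'s of mesh $n^{-1/2}$.

Apply Lemma \ref{l:tail} to all diagonal entries of $g$ and $\tilde g$ and to the $O(\log n)$ values $\eta=2^jt^2\le1$. By monotonicity, with probability $1-o(1)$ we have $\Im G_{xx}\le2\Lambda$ for all indices $x$ and all $\eta\in[t^2,1]$. Integrating \eqref{ward} from $\eta=1$ gives $|G_{xy}|\le1+2\Lambda\log t^{-2}\le n^\delta/2$.

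Finally, moving $z$ by $n^{-1/20}$ changes $G$ by at most $n^{-1/20}t^{-4}=o(1)$ in norm. Proposition \ref{p:reg} is proved.

\subsection{Proof of Proposition \ref{p:flow}}
We use the method of characteristics, as in \cite{HL,SW}, and omit $z$ from the notation. Let $\kappa=\delta/10$ and $\eta_+=n^{-1+\kappa}$. The function $\eta-t\,m_A(\eta)$ vanishes at $\eta_*$ and increases for $\eta\ge\eta_*$. It takes the value $\eta_+$ at some $\eta_0\in[\eta_*,6t]$. Put $m_0=m_A(\eta_0)\in[c_1/2,5]$ and $\eta_s=\eta_0-sm_0$ for $0\le s\le t$.

Let $\Xi_s$ be the matrix Brownian motion with $\Xi_t=\Xi$. Let $G_s,m_s,\Phi_s$ denote the quantities of $A+\Xi_s$ at $\eta_s$. It\^o's formula gives
\begin{equation}\label{ito}
\begin{split}
dG_s&=-G_s\,d\mathcal H_s\,G_s+i(m_s-m_0)G_s^2\,ds,\qquad \mathcal H_s=\begin{pmatrix}0&\Xi_s\\\Xi_s^*&0\end{pmatrix},\\
d\Phi_s&=n^{-1}\Re\tr(G_s\,d\mathcal H_s)+\big((m_s-m_0)^2-m_0^2\big)\,ds .
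\end{split}
\end{equation}

\emph{The trace.} Stop the process when $|m_s-m_0|$ reaches $n^{\kappa/2}/(n\eta_s)$. Until then $m_s=m_0(1+O(n^{-\kappa/2}))$. The martingale part of $m_s$ has quadratic variation at most
\[
C\int_0^s\frac{m_u\,du}{n^2\eta_u^3}\le\frac C{n^2\eta_s^2}.
\]
Apply the exponential martingale inequality on dyadic ranges of $\eta_s$. With overwhelming probability, this martingale is bounded by $n^{\kappa/4}/(n\eta_s)$ for all $s$. The drift of $m_s$ is at most $|m_s-m_0|\,m_s/\eta_s$ in modulus, and $\exp\int_u^s(m_{u'}/\eta_{u'})\,du'\le2\eta_u/\eta_s$. Gronwall's inequality gives $|m_s-m_0|\le Cn^{\kappa/4}\log n/(n\eta_s)$. So with overwhelming probability the process is never stopped.

\emph{The entries.} Let $x,y$ be deterministic unit vectors, and put $\varpi=(\Im(G_0)_{xx}\Im(G_0)_{yy})^{1/2}$. Stop the process also when $\Im(G_s)_{xx}$ or $\Im(G_s)_{yy}$ doubles. By the Ward identity, the martingale part of $(G_s)_{xy}$ has quadratic variation at most $C\varpi^2\int ds/(n\eta_s^2)\le C\varpi^2n^{-\kappa}$. By \eqref{ward}, the total drift is at most $C\varpi n^{-\kappa/2}$. The case $x=y$ shows that the new stopping time is not reached either. Hence, with overwhelming probability,
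\begin{equation}\label{iso}
|G_M(\eta_+)_{xy}-G_A(\eta_0)_{xy}|\le n^{-\kappa/4}\varpi,\qquad m_M(\eta_+)\le6 .
\end{equation}
In particular, the entries of $G_M(\eta_+)$ are at most $2n^\delta$. By monotonicity, $\Im G_M(\eta)_{xx}\le2n^\delta\eta_+/\eta$ for $\eta\le\eta_+$. Integrating \eqref{ward} down to $\eta_-$ gives the first bound in \eqref{flow1}.

\emph{The determinant.} The martingale part of $n\Phi_s$ has quadratic variation $O(\log n)$, and $\int(m_s-m_0)^2ds=O(1/n)$. Hence, with overwhelming probability,
\[
\Phi_M(\eta_+)=V(\eta_0)+O(\eta_+),\qquad V=\Phi_A-t\,m_A^2 .
\]
We have $V(\eta_*)=U_A$ and $V'=2m_A\,(\eta-t\,m_A)'$, so $V(\eta_0)=U_A+O(\eta_+)$. By monotonicity of $\eta\,m_M(\eta)$, we also have $\Phi_M(\eta_+)-\Phi_M(\eta_-)=O(\eta_+\log n)$. This proves the second bound in \eqref{flow1}.

\emph{The smallest singular values.} Let $\mathsf s_1\le\mathsf s_2\le\dots$ be the singular values of $M-z$. The random variable in \eqref{flow2} equals $\sum_i\log(1+\eta_-^2/\mathsf s_i^2)$. Let $u_a$ be the left singular vectors of $A-z$, with singular values $\alpha_a$, and put $\chi_a=\|(M-z)^{-1}u_a\|^2$.

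As in \cite{SST}, $\chi_a^{-1/2}$ is the distance from the row $u_a^*(M-z)$ to the span of the other rows $u_{a'}^*(M-z)$. These rows are independent Gaussian vectors. Thus $\Pb(\chi_a>y)\le1/(\tau y)$, and
\begin{equation}\label{logchi}
\E\log(1+2\eta_-^2\chi_a)\le C\eta_-^2\tau^{-1}\log n .
\end{equation}
Since $\mathsf s_1^{-2}\le\sum_a\chi_a$, the same tail bound shows that the variable in \eqref{flow2} has second moment at most $n^C$. So we may restrict ourselves to the event that \eqref{iso} holds for $x=y=(u_a,0)$ and all $a$.

On this event, at most $Cn^\kappa$ of the $\mathsf s_i$ lie below $\eta_+$. The others contribute at most $2\eta_-^2\,n\,m_M(\eta_+)/\eta_+\le n^{-2\delta}$.

Let $\mathcal J=\{a:\alpha_a\le n^{2\kappa}\eta_0\}$. By \eqref{reg}, $|\mathcal J|\le Cn^{1+2\kappa}t$. Suppose that $\mathsf s_1\le\eta_+$, and let $u$ be the corresponding left singular vector of $M-z$. Then
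\[
\sum_{a\notin\mathcal J}|u_a^*u|^2\le2\eta_+\sum_{a\notin\mathcal J}\frac{2\eta_0}{\alpha_a^2+\eta_0^2}\le8\eta_+n^{1-2\kappa}\,m_A(n^{2\kappa}\eta_0)\le\frac12 .
\]
Since $\chi_a\ge|u_a^*u|^2/\mathsf s_1^2$, we get $\mathsf s_1^{-2}\le2\sum_{a\in\mathcal J}\chi_a$. By \eqref{logchi} and the subadditivity of $\log(1+x)$, the singular values below $\eta_+$ contribute in expectation at most
\[
Cn^\kappa|\mathcal J|\,\eta_-^2\tau^{-1}\log n\le Cn^{3\kappa-2\delta}\log n .
\]
This proves \eqref{flow2}, and with it Proposition \ref{p:flow}.

\section{Comparison of the ensembles}\label{s:comp}
We now choose $\nu_t$. Let $J=\lceil8/\varepsilon\rceil$. The monomials are linearly independent, so there are a real polynomial $P$, with $|P|\le1$ on $[0,1]$, and a constant $c_J>0$ such that
\[
\int_{|x|\le1}|x|^{2j}P(|x|^2)\,d^2x=\begin{cases}-c_J,&j=1,\\0,&j=0,2,3,\dots,J.\end{cases}
\]
By \eqref{w}, the density of $\nu$ is at least some $c_\nu>0$ near the origin. For small $t$ put
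\begin{equation}\label{choice}
\nu_t=\nu+\varsigma,\qquad \varsigma(dx)=c_\nu P(|x|^2/\theta^2)\,\mathbf 1_{|x|\le\theta}\,d^2x,\qquad\theta=\Big(\frac t{c_\nu c_J}\Big)^{1/4}.
\end{equation}
Then $\nu_t$ is positive and satisfies \eqref{nut}. Let $\|f\|_j$ be the supremum of the derivatives of order $j$ of a function $f$ on $\C$. Taylor's formula and the rotation invariance of $\varsigma$ give
\begin{equation}\label{taylor}
\int f\,d\varsigma=-t\,\partial\bar\partial f(0)+O\big(\theta^{2J+4}\|f\|_{2J+2}\big).
\end{equation}

\begin{prop}\label{p:comp}
Let $p\ge p_0$, let $\psi$ be a fixed smooth function on $\mathbb R$ which is bounded together with each of its derivatives, and let $S(M)$ be one of
\[
n^{1/3}\big(\Phi_M(z_0,\eta_-)-c_n\big),\qquad n\eta_-\,m_M(z,\eta_-),\qquad n\int f(\zeta)\,\Phi_M(z_0+\zeta/\sqrt n,\eta_-)\,d^2\zeta .
\]
Here $c_n$ is any deterministic number, $|z-z_0|\le n^{-1/20}$, and $f$ is a fixed continuous real function with compact support. Then
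\[
\E\psi(S(X))-\E\psi(S(Y+\Xi))=o(1).
\]
\end{prop}
\begin{proof}
We use Lindeberg's replacement, as in \cite{TV}. A cutoff makes the estimates uniform over all matrices, so that no bounds on the intermediate ensembles are needed.

Let $L=n^{4\delta}$ and $q=\lceil\log n\rceil$. Let $\mathcal Z$ be an $n^{-4}$-net of the disk $|z-z_0|\le n^{-1/20}$ with at most $n^8$ points. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\mathcal N(M)=\sum_{z\in\mathcal Z}\sum_{x,y\le2n}\big|G_M(z,\eta_-)_{xy}/L\big|^{2q},\qquad \mathcal F(M)=\chi(\mathcal N(M))\,\psi(S(M)).
\]
If $\mathcal N(M)\le2$, then all entries of $G_M(z,\eta_-)$ are at most $3L$ throughout the disk.

Consider derivatives of order $j\ge1$ in the real and imaginary parts of one entry of $M$. Those of $G_{xy}$ are sums of products of $j+1$ entries of $G$. Those of $n\Phi$ are sums of products of $j$ entries. Those of $n\eta m$ are sums of products of $j-1$ entries of $G$ and one entry of $\eta G^2$, which is bounded by \eqref{ward}. So on $\{\mathcal N\le2\}$ the derivatives of $S$ are $O(L^j)$.

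The sum $\mathcal N$ has at most $n^{11}$ terms. Hence, on $\{\mathcal N\le2\}$, H\"older's inequality gives $\sum|G_{xy}/L|^{2q-i}\le C_j$ for $i\le j$, and the derivatives of $\mathcal N$ are $O((qL)^j)$. Consequently, the derivatives of $\mathcal F$ of order $j$ are $O(n^{5\delta j})$ at \emph{every} matrix $M$.

Let $\phi(x)$ be $\mathcal F$ as a function of one entry, the others being fixed. Let $\xi$ be a circular Gaussian of variance $t/n$. Then
\begin{align*}
\E\phi(y_{11}+\xi)-\E\phi(x_{11})
&=\Big(1-\frac pn\Big)\big(\E\phi(\xi)-\phi(0)\big)+\frac1n\int\big(\E\phi(x+\xi)-\phi(x)\big)\,d\nu_t+\frac1n\int\phi\,d\varsigma\\
&=O\Big(\frac{t^2}{n^2}\|\phi\|_4+\frac t{n^2}\|\phi\|_2+\frac{\theta^{2J+4}}n\|\phi\|_{2J+2}\Big).
\end{align*}
Indeed, the term $(t/n)\,\partial\bar\partial\phi(0)$ of the first summand cancels the main term of \eqref{taylor}. We replace the $n^2$ entries one at a time. Since $\theta n^{5\delta}=O(n^{-\varepsilon/5})$, we obtain
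\[
\E\mathcal F(Y+\Xi)-\E\mathcal F(X)=O\big(t^2n^{20\delta}+t\,n^{10\delta}+n^{1-(2J+2)\varepsilon/5}\big)=o(1).
\]
By Propositions \ref{p:reg} and \ref{p:flow}, $\mathcal N(Y+\Xi)\le1$ with probability $1-o(1)$. Taking $\psi=1$ shows that $\E\chi(\mathcal N(X))=1-o(1)$ as well. So the cutoff can be removed in both ensembles.
\end{proof}

\section{Proof of the main results}\label{s:proof}
\subsection{The limit at fixed $t$}
To identify the scale, we need a polynomial rate of convergence for $\Phi_Y$. We obtain it by an interpolation of the kind used in \cite{GT,BGT}. In the next lemma, $t$ is any small number, not tied to $n$.

\begin{lem}\label{l:rate}
The limit $f_t(z,\eta)=\lim_{n\to\infty}\E\Phi_Y(z,\eta)$ exists. For $\eta\le1$,
\[
|\E\Phi_Y(z,\eta)-f_t(z,\eta)|\le C\eta^{-4}n^{-1/2},
\]
with $C$ independent of $t$ and $z$.
\end{lem}
\begin{proof}
Changing an entry by $x$ changes $n\Phi$ by at most $2|x|/\eta$. We may therefore replace each entry of $Y$ by the sum of the points of a Poisson process of intensity $\nu_t/n$, with an error $O(1/(n\eta))$ in $\E\Phi$. Let $f^{(n)}$ be the mean of $\Phi$ in this model. It suffices to prove that $|f^{(kn)}-f^{(n)}|\le C\eta^{-4}n^{-1/2}$ uniformly in $k$, since $f^{(n)}$ and $f^{(n')}$ can both be compared with $f^{(nn')}$.

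Split $N=kn$ indices into blocks $V_1,\dots,V_k$ of size $n$. For $s\in[0,1]$ give the entry $(i,j)$ the intensity $\lambda_{ij}\nu_t$, where
\[
\lambda_{ij}=\frac sn\,\mathbf 1_{i,j\text{ in the same block}}+\frac{1-s}N .
\]
At $s=0$ the mean of $\Phi$ is $f^{(N)}$, and at $s=1$ it is $f^{(n)}$. Define $g,\tilde g,W$ as in Section \ref{s:res}. Adding $x$ to the entry $(i,j)$ multiplies $e^{N\Phi}$ by
\[
R_{ij}(x)=|1+xW_{ji}|^2+|x|^2\tilde g_{ii}g_{jj}\ge(1+|x|/\eta)^{-2}.
\]
The lower bound holds because the reverse perturbation multiplies it by at most $(1+|x|/\eta)^2$. The differentiation formula for Poisson processes \cite[Chapter 19]{LP} gives
\[
N\partial_s\E\Phi=\sum_{i,j}\partial_s\lambda_{ij}\,\E\int\log R_{ij}\,d\nu_t .
\]
The integral equals $\Psi(\tilde g_{ii}g_{jj})+O(\eta^{-3}|W_{ji}|)$, where $\Psi(y)=\int\log(1+|x|^2y)\,d\nu_t$. We have $|\partial_s\lambda_{ij}|\le1/n$, $\sum|\partial_s\lambda_{ij}|\le2N$ and $\sum|W_{ji}|^2\le N\eta^{-2}$. By the Cauchy--Schwarz inequality the errors add up to $O(N\eta^{-4}n^{-1/2})$.

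Put $F_\alpha(u)=n^{-1}\sum_{i\in V_\alpha}\Psi(u\tilde g_{ii})$, and let $\alpha(j)$ be the block containing $j$. The main term is the expectation of
\[
\sum_j\Big(F_{\alpha(j)}(g_{jj})-\frac1k\sum_{\alpha}F_\alpha(g_{jj})\Big).
\]
By symmetry $\E F_\alpha(u)$ does not depend on $\alpha$. So the main term is at most
\[
2N\,\E\sup_{u\le1/\eta}|F_1(u)-\E F_1(u)|\le2N\int_0^{1/\eta}\big(\Var F_1'(u)\big)^{1/2}du
\]
in modulus.

The map $y\mapsto y\Psi'(uy)$ is $1$-Lipschitz. Put $\omega_a=\sum_{l\in V_1}|G_{la}|^2$ for $a\le2N$. Then $\omega_a\le\eta^{-2}$ and $\sum_a\omega_a\le n\eta^{-2}$. By the resolvent identity, adding $x$ to the entry $(i,j)$ changes $F_1'(u)$ by at most $n^{-1}|x|(1+|x|/\eta)(\omega_i+\omega_{N+j})$. All row and column sums of $(\lambda_{ij})$ equal $1$. The Poincar\'e inequality for Poisson processes \cite[Chapter 18]{LP} therefore gives
\[
\Var F_1'(u)\le Cn^{-2}\eta^{-2}\,\E\sum_a\omega_a^2\le C\eta^{-6}/n .
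\]
Hence $|\partial_s\E\Phi|\le C\eta^{-4}n^{-1/2}$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dens}}
Define the deterministic function
\[
U^{(t)}(z)=\max_{t^2\le\eta\le1}\big(f_t(z,\eta)-\eta^2/t\big).
\]
Like $\Phi$, it is Lipschitz in $z$. Let again $t\in I_n$. By the Efron--Stein inequality, $\Var\Phi_Y(z,1)\le C/n$ and $\Var m_Y(z,\eta)\le C/(n\eta^2)$. Since $\partial_\eta\Phi=2m$,
\[
\E\sup_{t^2\le\eta\le1}|\Phi_Y(z,\eta)-\E\Phi_Y(z,\eta)|=O_*(n^{-1/2}).
\]
Combine this with Lemma \ref{l:rate} and Proposition \ref{p:reg}. For each $z$ with $|z-z_0|\le n^{-1/20}$, with probability $1-o(1)$ the matrix $Y$ is regular at $z_0$ and
\begin{equation}\label{UY}
|U_Y(z)-U^{(t)}(z)|\le n^{-1/3}.
\end{equation}
By \eqref{flow1} and Proposition \ref{p:comp}, it follows that with probability $1-o(1)$
\begin{equation}\label{PhiX}
|\Phi_X(z_0,\eta_-)-U^{(t)}(z_0)|\le3n^{-1/3}.
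\end{equation}

The random variable $\Phi_X(z_0,\eta_-)$ does not depend on $t$. Hence $|U^{(t)}-U^{(t')}|\le6n^{-1/3}$ on $K$ for all $t,t'\in I_n$ and large $n$. For small $t$ and $t'\in[t/2,t]$ we take $n=\lceil t^{-1/\varepsilon}\rceil$ and get $|U^{(t)}-U^{(t')}|\le6t^{1/(3\varepsilon)}$. Since $K$ is arbitrary, $U^{(t)}$ converges locally uniformly on $\A_p$, as $t\to0$, to a continuous function $U$. Moreover,
\begin{equation}\label{Ut}
|U^{(t)}-U|=O(n^{-1/3}),\qquad t\in I_n,
\end{equation}
locally uniformly on $\A_p$.

Next consider the discrete Laplacian
\[
D_hU(z)=\frac{U(z+h)+U(z-h)+U(z+ih)+U(z-ih)-4U(z)}{4h^2},\qquad \tfrac12n^{-1/10}\le h\le n^{-1/10}.
\]
The third derivatives of $U_Y$ are $O_*(1)$, so $\sigma_Y(z_0)=D_hU_Y(z_0)+O_*(h)$. By \eqref{UY} and \eqref{Ut}, with probability $1-o(1)$
\begin{equation}\label{Dh}
|\sigma_Y(z_0)-D_hU(z_0)|\le O_*(h)+O(n^{-1/3}h^{-2})\le n^{-1/20}.
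\end{equation}
Comparing two values of $h$, we get $|D_hU-D_{h'}U|\le Ch^{1/2}$ on $K$ for small $h$ and $h'\in[2h/3,h]$. So $D_hU$ converges uniformly on $K$, with rate $h^{1/2}$, to a continuous function $\sigma_p$. This function equals $\partial_z\partial_{\bar z}U$ in the sense of distributions. Now \eqref{Dh} reads
\begin{equation}\label{sigmaY}
\sigma_Y(z_0)=\sigma_p(z_0)+O(n^{-1/20})\qquad\text{with probability }1-o(1).
\end{equation}
By \eqref{sigma}, $\sigma_p(z_0)\ge t^3-Cn^{-1/20}$. The right-hand side is positive for large $n$, so $\sigma_p(z_0)>0$.

It remains to remove the regularization. For a matrix $M$ let $\mathsf s_i$ be the singular values of $M-z$, and put $\rho_i=\eta_-^2/(\mathsf s_i^2+\eta_-^2)$. Then
\[
n\eta_-m_M(z,\eta_-)=\sum_i\rho_i,\qquad n\big(\Phi_M(z,\eta_-)-\Phi_M(z,0)\big)=-\sum_i\log(1-\rho_i).
\]
One of these sums tends to $0$ in probability if and only if the other does. For $M=Y+\Xi$ they do, by \eqref{flow2} and Proposition \ref{p:reg}. By Proposition \ref{p:comp} the same holds for $X$. Thus, for each deterministic $z$ with $|z-z_0|\le n^{-1/20}$,
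\begin{equation}\label{point}
n\big(\Phi_X(z,\eta_-)-\Phi_X(z,0)\big)\to0\quad\text{in probability.}
\end{equation}
Together with \eqref{PhiX} and \eqref{Ut}, this gives $\Phi_X(z_0,0)\to U(z_0)$ in probability.

We have $\int_K\log^2|z-\lambda|\,d^2z\le C(1+|\lambda|^2)$ and $\sum|\lambda_j|^2\le\tr XX^*$. So the functions $\Phi_X(\cdot,0)$ are bounded in $L^2(K)$ in probability, and they converge to $U$ in $L^1(K)$ in probability. The empirical eigenvalue distribution is $(4\pi)^{-1}\Delta\Phi_X(\cdot,0)$, and Theorem \ref{thm:dens} follows.

\subsection{Proof of Theorem \ref{thm:main}}
Take $t=n^{-\varepsilon}$. For a matrix $M$ put
\[
u_M(\zeta)=n\Phi_M(z_0+\zeta/\sqrt n,0),\qquad \tilde u_M(\zeta)=n\Phi_M(z_0+\zeta/\sqrt n,\eta_-),\qquad v_M=\tilde u_M-u_M\ge0 .
\]
Both $u_M$ and $\tilde u_M$ are subharmonic. The measure $(4\pi)^{-1}\Delta u_M$ counts the points $\sqrt n(\lambda-z_0)$, where $\lambda$ runs over the eigenvalues of $M$. Let $\Pi$ be the Ginibre process dilated by the factor $\sigma_p(z_0)^{-1/2}$.

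Condition on $Y$ and apply Proposition \ref{p:reg}, \eqref{sigmaY} and Proposition \ref{p:gauss}. The Ginibre process is determined by its correlation functions, so $(4\pi)^{-1}\Delta u_{Y+\Xi}$ converges in distribution to $\Pi$. By \eqref{flow2}, $v_{Y+\Xi}\to0$ in $L^1_{\mathrm{loc}}$ in probability. Hence, for every real $f\in C_c^\infty(\C)$,
\begin{equation}\label{regconv}
\frac1{4\pi}\int\tilde u_M\,\Delta f\ \longrightarrow\ \int f\,d\Pi\qquad\text{in distribution}
\end{equation}
for $M=Y+\Xi$. By Proposition \ref{p:comp}, \eqref{regconv} also holds for $M=X$.

It remains to prove that $v=v_X\to0$ in $L^1_{\mathrm{loc}}$ in probability. By \eqref{point}, $v(\zeta)\to0$ in probability for each $\zeta$. By \eqref{regconv}, the positive measure $\mathfrak m=(2\pi)^{-1}\Delta\tilde u_X$ has a tight mass on every disk.

For $0<\varrho<1$ let $k_\varrho(\zeta)$ be the average of $\log|\cdot|$ over the disk of radius $\varrho$ around $\zeta$, minus $\log|\zeta|$. This function is non-negative, vanishes for $|\zeta|>\varrho$, and has integral $C\varrho^2$. Since $\Delta v\le2\pi\mathfrak m$, the Riesz decomposition shows that the average of $v$ over that disk is at most $v(\zeta)+(k_\varrho*\mathfrak m)(\zeta)$.

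Let $\omega$ be uniform in the unit square and independent of $X$. The disks of radius $\varrho$ centered at the points of $\varrho(\mathbb Z+i\mathbb Z+\omega)$ cover the plane. Therefore
\[
\int_{|\zeta|\le R}v\le\pi\varrho^2\sum v(\zeta)+\pi\varrho^2\sum(k_\varrho*\mathfrak m)(\zeta),
\]
where the sums run over the lattice points with $|\zeta|\le R+1$. For fixed $\varrho$ the first sum has a bounded number of terms and tends to $0$ in probability. The average of the second term over $\omega$ is at most $C\varrho^2\,\mathfrak m(\{|\zeta|\le R+2\})$. Letting $n\to\infty$ and then $\varrho\to0$ proves the claim.

Thus \eqref{regconv} holds with $u_X$ in place of $\tilde u_X$. That is, $\sum_jf(\sqrt n(\lambda_j-z_0))$ converges in distribution to $\int f\,d\Pi$ for every real $f\in C_c^\infty(\C)$. This is equivalent to the convergence of the point processes, and Theorem \ref{thm:main} is proved.

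\end{document}
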